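\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{Proof}{\par\medskip\noindent{\em Proof.} \rm}{\hfill$\square$\par\medbreak}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{\bf Control problems on compact quotients\\ of a product of hyperbolic planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

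\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation with a bounded potential on an arbitrary compact irreducible quotient of a product of two or more hyperbolic planes. Taking Fourier transforms along horocycles, we prove an inverse inequality on every nonempty open set and in every positive time, and we deduce exact controllability. In particular, Laplace eigenfunctions have mass bounded from below on every such set, even if the quotient contains closed totally geodesic hyperbolic surfaces.
\end{abstract}

\bigskip\noindent
{\bf Keywords:} Schr\"odinger equation; locally symmetric spaces; gap theorems; uncertainty principles; reachability.

\section{Introduction}

The subject of this paper is the internal control of the Schr\"odinger equation on compact irreducible quotients of $(\Hy^2)^d$, $d\ge2$. We show that any target can be reached in any positive time by a control supported in any nonempty open set.

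On a compact manifold the Schr\"odinger equation is controllable from every open set that meets all geodesics \cite{Le}. This condition is not necessary. On flat tori every nonempty open set will do, as was shown in \cite{Ha,Ja,Ko} by means of inequalities of Ingham type \cite{In}; see \cite{AM} for equations with a potential. For compact quotients of symmetric spaces of noncompact type the question is tied to that of bounding from below the mass of eigenfunctions on an open set. The literature has developed along three lines.

\begin{itemize}
\item[$a)$] Surfaces. Dyatlov and Jin \cite{DJ} proved the lower bound on every open subset of a hyperbolic surface, using the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}. Jin \cite{Ji} deduced controllability, and variable curvature was treated in \cite{DJN}.

\item[$b)$] Rank one, in higher dimension. Athreya, Dyatlov and Miller \cite{ADM} considered complex hyperbolic quotients. Kim and Miller \cite{KM} considered real hyperbolic ones, using Cohen's uncertainty principle \cite{Co}. In both papers the support of a semiclassical measure is shown to contain the cosphere bundle of a closed totally geodesic submanifold. Arbitrary open sets are therefore covered only when no proper submanifold of the relevant kind exists. For quantum cat maps the analogous obstruction really occurs \cite{DJe,Ki}.

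\item[$c)$] Higher rank. Here the results concern joint eigenfunctions of all the invariant differential operators, whose limit measures have additional invariance; see \cite{Lin,SV,SV2}. The closest to our subject is due to Anantharaman and Silberman \cite{AS}, who found a Haar component on certain quotients of $SL_n(\R)$ for regular spectral parameters. Such results do not apply to superpositions of joint eigenfunctions, which a control theorem has to include. We know of no published result on control from arbitrary open sets in higher rank.
\end{itemize}

We follow line $c)$, and we remove the obstruction met in $b)$ for all irreducible quotients of a product of hyperbolic planes. Let $\Gamma\subset PSL_2(\R)^d$, $d\ge2$, be a torsion free, irreducible, cocompact lattice, and let $M=\Gamma\backslash(\Hy^2)^d$. Given a real $V\in L^\infty(M)$ and a nonempty open set $\omega\subset M$, we consider
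\begin{equation}\label{eq:control}
\begin{cases}
iy_t+\Delta y-Vy=\one_\omega\,p & \text{in }(0,T)\times M,\\
y(0)=0 .
\end{cases}
\end{equation}
The reachability problem asks, for given $T>0$ and $y_1\in L^2(M)$, for a control $p\in L^2((0,T)\times\omega)$ such that $y(T)=y_1$. We solve it with no further assumption on $\Gamma$, $\omega$ or $T$ (Theorem~\ref{th:reach}). Many of these manifolds contain closed totally geodesic hyperbolic surfaces. This happens, for instance, when $\Gamma$ comes from a division algebra obtained by extending the scalars of an indefinite rational quaternion algebra to a totally real field.

The Hilbert Uniqueness Method \cite{Li} reduces the problem to an inverse inequality. We derive the latter from the estimate
\begin{equation}\label{eq:res}
\|u\|_{L^2(M)}\le C\|u\|_{L^2(\omega)}+C\,\frac{\log\tau}{\sqrt\tau}\,\|(\Delta+\tau)u\|_{L^2(M)},
\qquad u\in H^2(M),\quad\tau\ge\tau_0 .
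\end{equation}
As in \cite{DJ}, we propagate the smallness on $\omega$ for a logarithmic time and then contradict an uncertainty principle. Three difficulties have to be overcome.

\begin{enumerate}
\item The expansion rates of the geodesic flow depend on the direction, and they may coincide, nearly coincide or vanish. We isolate one direction by averaging over a small neighbourhood of the identity of the group. Then, as in \cite{DJe,ADM}, we keep only the fastest factors. The outcome is a statement about the ordinary Fourier transform along stable horocycles (Proposition~\ref{pr:fourier}). No pseudodifferential calculus is needed.

\item Lines in a horosphere need not be dense. We use a gap theorem that needs holes only on the lines through one point and along one sequence of scales (Lemma~\ref{le:gap}). By Ratner's theorem, the remaining case is that of a limit measure carried by countably many families of totally geodesic surfaces.

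\item Near such a surface the gap theorem gives no information, since the Fourier transform of the length measure on a line is carried by a line. However, on a nearby horosphere the surface leaves a trace which is a hyperbola. Its curvature gives a second uncertainty principle (Lemma~\ref{le:curved}), and from it we deduce that these families carry no mass (Proposition~\ref{pr:null}). This is the main new step.
\end{enumerate}

The paper is organized as follows. Section~2 collects notation and facts on horocycles. Section~3 recalls the Hilbert Uniqueness Method. Section~4 contains the analysis of approximate eigenfunctions. The inverse inequality is proved in Section~5, and the reachability result in Section~6.

\section{Preliminaries}

Let $G=G_1\times\dots\times G_d$ with $G_j=PSL_2(\R)$, and let $Q=\Gamma\backslash G$, so that $M=Q/PSO(2)^d$. Irreducibility means that $\Gamma G_j$ is dense in $G$ for every $j$; see \cite[Chapter V]{Rag}. We normalize the Haar measure so that it projects to the volume of $M$, and we write $\|\cdot\|$ for $L^2$ norms. Functions on $M$ are regarded as functions on $Q$. Functions and measures on $Q$ are lifted to the coverings of $Q$ without change of notation. All Fourier transforms are unitary. In Sections 4 and 5, $C$ denotes a constant that may change from line to line.

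Set
\[
X=\frac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
W=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
A direct computation gives
\begin{equation}\label{eq:ad}
\begin{aligned}
e^{-rU}Xe^{rU}&=X+rU, & e^{-rU}We^{rU}&=W-2rX-r^2U,\\
e^{\sigma W}Xe^{-\sigma W}&=X+\sigma W,\qquad & e^{\sigma W}Ue^{-\sigma W}&=U-2\sigma X-\sigma^2W .
\end{aligned}
\end{equation}
We denote by $X_j,U_j,W_j$ the copies of these matrices in the $j$-th factor of the Lie algebra $\mathfrak g$ of $G$. They act on $Q$ as left invariant vector fields. The operators $R(g)\varphi(x)=\varphi(xg)$ are unitary on $L^2(Q)$, and $ZR(g)=R(g)(g^{-1}Zg)$ for $Z\in\mathfrak g$. The Casimir operators
\[
\Omega_j=X_j^2+\tfrac12(U_jW_j+W_jU_j)
\]
commute with $R(G)$, and their sum equals $\Delta$ on functions on $M$. For $r\in\R^d$ we put
\[
n(r)=\exp\sum_j r_jU_j,\qquad m(r)=\exp\sum_jr_jW_j .
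\]
Finally, $k_0\in G$ is the element with all components equal to $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Conjugation by $k_0$ sends $X_j,U_j,W_j$ to $-X_j,-W_j,-U_j$.

We will use three known facts.
\begin{itemize}
\item If $v\in\mathfrak g$ is nilpotent, the closure of $\Gamma\exp(\R v)$ is $\Gamma H$, where $H\supset\exp(\R v)$ is a closed connected subgroup and $\Gamma\cap H$ is a lattice in $H$ (Ratner \cite{Ra}).
\item The Zariski closure of a lattice in a closed linear group $H$ contains every unipotent element of $H$ (Borel's density theorem, in the form given in \cite[\S4.7]{Mo}).
\item Every element of the cocompact lattice $\Gamma$ is semisimple, since its conjugacy class in $G$ is closed.
\end{itemize}

\begin{lemma}\label{le:ratner}
There is a countable set $\mathcal W$ of real $2\times2$ matrices of determinant $\pm1$ with the following property. If $g\in G$, $e\in\R^d\setminus\{0\}$ and the orbit $\Gamma g\,n(\R e)$ is not dense in $Q$, then there exist $i\ne j$ with $e_ie_j\ne0$ and $w\in\mathcal W$ such that $g_i^{-1}wg_j$ is upper triangular.

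In particular, for each $j$, all orbits of $\exp(\R U_j)$ and of $\exp(\R W_j)$ are dense.
\end{lemma}

\begin{Proof}
Let $v=g\big(\sum e_jU_j\big)g^{-1}$ and let $H$ be given by Ratner's theorem. The lattice $\Gamma'=\Gamma\cap H$ is cocompact in $H$, hence finitely generated, so there are only countably many possibilities for $\Gamma'$. Let $\mathfrak z$ be the Lie algebra of its Zariski closure. It contains $v$ and normalizes the Lie algebra $\mathfrak h$ of $H$.

Take $i$ with $e_i\ne0$. We claim that $\mathfrak z$ projects onto the $i$-th factor. Otherwise its projection is $\R v_i$ or the Borel subalgebra containing $v_i$, and the projection of $\Gamma'$ lies in a Borel subgroup of $G_i$. Its commutators are both unipotent and semisimple, hence trivial. So this projection is an abelian group of semisimple elements, and its Zariski closure cannot contain $\exp v_i$. This is a contradiction.

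The projection of $\mathfrak z$ onto the $i$-th factor vanishes on the radical and on all the simple ideals of a Levi subalgebra except one, say $\mathfrak s\cong\mathfrak{sl}_2(\R)$. Suppose that $\mathfrak s$ has zero projection on every other factor. Then $\mathfrak s$ is the Lie algebra of $G_i$, and $\mathfrak h\cap\mathfrak s\supset[\mathfrak s,v]$ is a nonzero ideal of $\mathfrak s$. Hence $G_i\subset H$ and the orbit is dense, contrary to our assumption.

Therefore $\mathfrak s$ projects onto some factor $j\ne i$, and the two projections of $\mathfrak z$ have the same kernel. They differ by an automorphism of $\mathfrak{sl}_2(\R)$, that is, $Z_i=wZ_jw^{-1}$ for all $Z\in\mathfrak z$, where $\pm w$ depends only on $\Gamma',i,j$. Taking $Z=v$, we find that $e_j\neq0$ and that $g_i^{-1}wg_j$ normalizes $\R U$. This proves the first statement. The second follows by taking a coordinate vector for $e$ and conjugating by $k_0$.
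\end{Proof}

\section{The Hilbert Uniqueness Method}\label{se:HUM}

The operator $L=-\Delta+V$ with domain $H^2(M)$ is self-adjoint and has compact resolvent. Let $\tau_1<\tau_2<\cdots$ be its distinct eigenvalues. The solution of the adjoint problem $iz_t=Lz$, $z(0)=z^0$, is the Fourier series
\begin{equation}\label{eq:series}
z(t)=e^{-itL}z^0=\sum_{k=1}^\infty z_ke^{-i\tau_kt},
\end{equation}
where $z_k$ is the projection of $z^0$ on the $k$-th eigenspace. If we choose $p=iz$ in \eqref{eq:control}, Duhamel's formula gives
\[
y(T)=e^{-iTL}\Psi z^0,\qquad \Psi=\int_0^Te^{itL}\one_\omega e^{-itL}\,dt .
\]
The operator $\Psi$ is bounded and self-adjoint on $L^2(M)$, and $\langle\Psi z^0,z^0\rangle=\int_0^T\|z(t)\|_{L^2(\omega)}^2dt$. Thus $\Psi$ is an isomorphism, and every target is reachable, as soon as the inverse inequality
\begin{equation}\label{eq:inverse}
\sum_{k=1}^\infty\|z_k\|^2\le C\int_0^T\|z(t)\|^2_{L^2(\omega)}\,dt
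\end{equation}
holds for all $z^0\in L^2(M)$.

\section{Spectral analysis}\label{se:spectral}

For $h>0$ and $Z\in\mathfrak g$ let $\hat Z=-ihZ$, which is a symmetric operator. Put $P_j=-h^2\Omega_j$ and $P=\sum P_j$. We work along a sequence $h\to0$, usually omit the index $h$, and pass to subsequences when convenient.

We call a sequence $\psi\in C^\infty(Q)$ {\em admissible} if $\|\psi\|=1$ and there are vectors $\la=\la(h)\in[0,\infty)^d$ such that, for all $j$,
\begin{equation}\label{eq:adm}
\|(P-1)\psi\|=o\Big(\frac h{|\log h|}\Big),\qquad
\|(\hat X_j-\la_j)\psi\|+\|\hat U_j\psi\|+\|\hat W_j\psi\|=O(\sqrt h).
\end{equation}
The second condition says that $\psi$ is a localized vector, as in \cite{NV}. The next lemma is a version, for approximate eigenfunctions of $\Delta$ alone, of the lifts used in \cite{Lin,SV}.

\begin{lemma}\label{le:lift}
Let $u\in C^\infty(M)$ satisfy $\|u\|=1$, $\|(P-1)u\|=o(h/|\log h|)$ and $\|u\|_{L^2(\omega)}\to0$. If $\omega'\Subset\omega$ is open, there is an admissible sequence $\psi$ whose $L^2$ norm on the preimage $\widetilde\omega'$ of $\omega'$ in $Q$ tends to zero.
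\end{lemma}

\begin{Proof}
Fix $\phi\in C_c^\infty(\mathfrak g)$ with $\|\phi\|=1$. Let $u_\xi$, $\xi\in\mathfrak g^*$, be the Fourier transform of the $L^2(Q)$-valued function
\[
Z\longmapsto h^{-3d/4}\phi(Z/\sqrt h)\,R(e^Z)u .
\]
By Plancherel's theorem $\|u_\xi\|^2d\xi$ is a probability measure and, for small $h$,
\[
\int\|(P-1)u_\xi\|^2d\xi=\|(P-1)u\|^2,\qquad
\int\|u_\xi\|^2_{L^2(\widetilde\omega')}d\xi\le\|u\|^2_{L^2(\omega)} .
\]
Let $Y\in\mathfrak g$. Both $YR(e^Z)u$ and the derivative of $Z\mapsto R(e^Z)u$ in the direction $Y$ have the form $R(e^Z)Y'u$ with $Y'=Y+O(|Z|)$. Moreover $\|\hat Y u\|\le C|Y|$, because $\|h\nabla u\|^2=\langle Pu,u\rangle$ is bounded, and $(U_j-W_j)u=0$. Hence Plancherel's theorem also gives
\[
\int\|(\hat Y-h\xi(Y))u_\xi\|^2d\xi\le Ch|Y|^2,\qquad
\int\|(\hat U_j-\hat W_j)u_\xi\|^2d\xi\le Ch .
\]
Let $Y$ run over a basis of $\mathfrak g$. By Chebyshev's inequality there is $\xi$ with $u_\xi\ne0$ such that $\psi=u_\xi/\|u_\xi\|$ satisfies all these bounds, without the integrals, up to a constant factor. It follows that $h\xi(U_j-W_j)=O(\sqrt h)$.

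The group $PSO(2)$ acts by rotations on the plane spanned by $X$ and $U+W$. After replacing $\psi$ by $R(k)\psi$ for a suitable $k\in PSO(2)^d$, we may thus assume that $\xi(U_j+W_j)=0$ and $\la_j:=h\xi(X_j)\ge0$. Since $\widetilde\omega'k=\widetilde\omega'$, the lemma follows.
\end{Proof}

From now on $\psi$ is an admissible sequence. Since $\langle P\psi,\psi\rangle=\sum\|\hat X_j\psi\|^2+O(h)$, we may assume that $\la\to\la^0$ with $|\la^0|=1$. We may also assume that $|\psi|^2dx$ converges weakly to a probability measure $\mu$ on $Q$, which we call a {\em limit measure}. Set
\[
\cX=\sum_j\la_jX_j,\quad a_t=e^{t\cX},\qquad
\cX^0=\sum_j\la^0_jX_j,\quad a^0_t=e^{t\cX^0},\qquad \Lambda=\max_j\la_j^0 .
\]
We have $a_{-t}U_ja_t=e^{-\la_jt}U_j$ and $a_{-t}W_ja_t=e^{\la_jt}W_j$. So the orbits of $n$ are stable and those of $m$ are unstable. We also introduce
\[
N_j=(\hat X_j-\la_j)^2+\tfrac12(\hat U_j\hat W_j+\hat W_j\hat U_j)=P_j-2\la_j\hat X_j+\la_j^2
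\]
and, for $F,\varphi\in C^\infty(Q)$ with $F$ real,
\[
E_j(F,\varphi)=\|X_jF\|_\infty\|(\hat X_j-\la_j)\varphi\|
+\|W_jF\|_\infty\|\hat U_j\varphi\|+\|U_jF\|_\infty\|\hat W_j\varphi\| .
\]

\begin{lemma}
We have
\begin{gather}
|\langle[N_j,F]\varphi,\varphi\rangle|\le2h\|\varphi\|\,E_j(F,\varphi),\label{eq:comm}\\
\Big|\int_Q(\cX F)|\varphi|^2dx\Big|\le\|\varphi\|\Big(h^{-1}\|F\|_\infty\|(P-1)\varphi\|+\sum_jE_j(F,\varphi)\Big).\label{eq:transport}
\end{gather}
In particular $\mu$ is invariant under $x\mapsto xa^0_t$.
\end{lemma}

\begin{Proof}
The first bound follows from $[AB,F]=A[B,F]+[A,F]B$ and $[\hat Z,F]=-ihZF$, if in the first term we move the symmetric operator $A$ to the other side of the scalar product. For the second, note that $2ih\,\cX F=\sum_j[N_j,F]-[P-1,F]$. Taking $\varphi=\psi$, we get $\int\cX^0F\,d\mu=0$.
\end{Proof}

We now single out the fastest factors. Let $t_h=|\log h|/\max_j\la_j$. We may assume that each of the numbers $he^{\la_jt_h}\in(0,1]$ has a limit, and we put
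\[
J=\{j:\ \lim he^{\la_jt_h}>0\}.
\]
This set is nonempty, and $\la^0_j=\Lambda$ for $j\in J$. We regard $\R^J$ as a subspace of $\R^d$. Observe that
\[
\eps_h:=\sum_{j\notin J}\sqrt h\int_0^{t_h/2}e^{\la_js}ds\longrightarrow0 .
\]
Indeed, the $j$-th term is $O\big((he^{\la_jt_h})^{1/2}\big)$ if $\la_j^0>0$, and it is $O(h^{1/4})$ if $\la_j^0=0$.

Next we modify $\psi$ in the other factors. Since $Q$ is compact, $L^2(Q)$ is a Hilbert sum of irreducible representations, on each of which $P_j$ is a real scalar. Hence $e^{isP_j}$ is unitary, commutes with $R(G)$ and preserves $C^\infty(Q)$. Define
\[
\psi(s)=\prod_{j\notin J}\Big(e^{-is(P_j+\la_j^2)/2h}R(e^{s\la_jX_j})\Big)\psi,\qquad \psi^+=\psi(t_h/2).
\]
The norms in \eqref{eq:adm} are the same for $\psi(s)$ as for $\psi$, except that
\begin{equation}\label{eq:slow}
\|\hat U_j\psi(s)\|\le C\sqrt h\,e^{-\la_js},\qquad
\|\hat W_j\psi(s)\|\le C\sqrt h\,e^{\la_js}\qquad(j\notin J).
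\end{equation}
Since $2ih\,\psi'(s)=\sum_{j\notin J}N_j\psi(s)$, inequality \eqref{eq:comm} yields
\begin{equation}\label{eq:same}
\Big|\int_QF\,(|\psi^+|^2-|\psi|^2)\,dx\Big|\le C\eps_h\sum_{j\notin J}\big(\|X_jF\|_\infty+\|U_jF\|_\infty+\|W_jF\|_\infty\big).
\end{equation}
In particular $|\psi^+|^2dx\to\mu$.

Fix a real $\phi\in C_c^\infty(\R^J)$ supported in the unit ball, with $\|\phi\|=1$. For $0<\delta<1$ and $x\in Q$ set
\[
f_x(r)=\delta^{-|J|/2}\phi(r/\delta)\,\psi^+(xn(r)),\qquad
v_x(r)=\delta^{|J|}f_x(\delta^2r),\qquad r\in\R^J .
\]
Then $\int_Q\|f_x\|^2dx=\int_Q\|v_x\|^2dx=1$. To a frequency $\zeta\in\R^J$ we associate $\sigma\in\R^J$ by $\sigma_j=h\zeta_j/(2\la_j)$, and we define a measure $\nu$ on $Q$ by
\[
\int F\,d\nu=\int_Q\int_{|\zeta|^2\le1/(\delta h)}F(xm(\sigma))\,|\hat f_x(\zeta)|^2\,d\zeta\,dx .
\]
The next proposition says that the frequency along a stable horocycle is a coordinate on an unstable one. In it the constants do not depend on $\delta$, and $o(1)$ refers to $h\to0$ with $\delta$ fixed.

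\begin{proposition}\label{pr:fourier}
The following properties hold.
\begin{itemize}
\item[(i)] Let $\cB\subset G$ be compact and let $\cB'$ be a compact neighbourhood of $\cB$. Let $E=E_h\subset G$ be Borel sets defined by conditions on $(g_j)_{j\in J}$ only. If $\delta$ is small in terms of $\cB$ and $\cB'$, then
\[
\int_{\cB\cap E}|\psi|^2dg\le\int_{\cB'}\int_{\{r:\,gn(r)\in E\}}|f_g(r)|^2\,dr\,dg+o(1).
\]
\item[(ii)] For small $h$ we have $\int_Q\int|\zeta|^2|\hat f_x(\zeta)|^2d\zeta\,dx\le C/h$. For every Lipschitz function $F$,
\[
\Big|\int F\,d\nu-\int F\,d\mu\Big|\le C\delta\,(\|F\|_\infty+\|\nabla F\|_\infty)+o(1).
\]
\item[(iii)] Let $F=F_h$ be real and smooth. Assume that $|W_jF|\le h^{-1/2}$ for $j\in J$, and that $F$ and its derivatives along all the other fields $X_j,U_j,W_j$ are bounded by $1$. Then $|\int\cX F\,d\nu|\le C\delta+o(1)$.
\item[(iv)] Let $t=t_h-2|\log\delta|/\Lambda$. There are diagonal matrices $B$, converging as $h\to0$ to a positive definite matrix $B^0$ independent of $\delta$, such that for every real $F\in C^\infty(Q)$
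\[
\Big|\int_Q\int F\big(xa_tm(B\zeta)\big)|\hat v_x(\zeta)|^2d\zeta\,dx-\int F\,d\mu\Big|\le C\delta\|F\|_{C^1}+o(1).
\]
\end{itemize}
\end{proposition}

\begin{Proof}
(i) Take a smooth $\chi$ with $\one_\cB\le\chi\le1$, supported in the interior of $\cB'$. Apply \eqref{eq:same} to the sum over $\Gamma$ of the translates of $\chi\one_E$. This is allowed, because $\one_E$ can be approximated by smooth functions of $(g_j)_{j\in J}$, whose derivatives do not appear in \e{}qref{eq:same}. By invariance of the Haar measure,
\[
\int_G\chi\one_E|\psi^+|^2dg=\int_G\int(\chi\one_E)(gn(r))\,|f_g(r)|^2dr\,dg ,
\]
and (i) follows.

(ii) Write $\psi_\zeta(x)=\hat f_x(\zeta)$ and $[\![\varphi_\zeta]\!]^2=\int\|\varphi_\zeta\|^2d\zeta$. Thus $\zeta\mapsto\psi_\zeta$ is the Fourier transform of $\delta^{-|J|/2}\phi(r/\delta)R(n(r))\psi^+$. Let $j\in J$ and $h\le\delta^2$. We use Plancherel's theorem, the identity $U_jR(n(r))=\partial_{r_j}R(n(r))$ and the first line of \eqref{eq:ad}, and obtain
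\begin{equation}\label{eq:mom1}
[\![(\hat U_j-h\zeta_j)\psi_\zeta]\!]\le\frac{Ch}\delta,\qquad
[\![(\hat X_j-\la_j)\psi_\zeta]\!]\le C\sqrt h,\qquad
[\![\hat W_j\psi_\zeta]\!]\le C\delta .
\end{equation}
Since $[\![\hat U_j\psi_\zeta]\!]=\|\hat U_j\psi^+\|\le C\sqrt h$, the first claim follows. So the frequencies omitted in the definition of $\nu$ have mass at most $C\delta$, while for the others $|\sigma|\le C\sqrt{h/\delta}\to0$. Moreover, $\int_QF(x)\|f_x\|^2dx$ differs from $\int_QF|\psi^+|^2dx$ by at most $C\delta\|\nabla F\|_\infty$. This gives the second claim.

(iii) Put $\varphi_\zeta=R(m(-\sigma))\psi_\zeta$ if $|\zeta|^2\le1/(\delta h)$, and $\varphi_\zeta=0$ otherwise. Then $\nu$ has density $\int|\varphi_\zeta|^2d\zeta$. By the second line of \eqref{eq:ad} and the choice of $\sigma$, for $j\in J$,
\begin{align*}
\hat U_jR(m(-\sigma))&=R(m(-\sigma))\big((\hat U_j-h\zeta_j)-2\sigma_j(\hat X_j-\la_j)-\sigma_j^2\hat W_j\big),\\
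\hat X_jR(m(-\sigma))&=R(m(-\sigma))(\hat X_j+\sigma_j\hat W_j).
\end{align*}
Therefore \eqref{eq:mom1} implies
\begin{equation}\label{eq:mom2}
[\![\hat U_j\varphi_\zeta]\!]\le\frac{Ch}\delta,\qquad
[\![(\hat X_j-\la_j)\varphi_\zeta]\!]\le C\sqrt h,\qquad
[\![\hat W_j\varphi_\zeta]\!]\le C\delta\qquad(j\in J).
\end{equation}
For $P-1$, and for the operators with $j\notin J$, the corresponding norms are at most those of $\psi^+$. It remains to apply \eqref{eq:transport} to $\varphi_\zeta$, integrate in $\zeta$ and use the Cauchy--Schwarz inequality.

(iv) We argue in the same way with $F_s(x)=F(xa_s)$. Here $\partial_sF_s=\cX F_s$, and the supremum norms of the derivatives along $X_j$, $U_j$, $W_j$ are those of $F$ multiplied by $1$, $e^{-\la_js}$, $e^{\la_js}$. By \eqref{eq:adm}, \eqref{eq:slow} and \eqref{eq:mom2},
\begin{multline*}
\Big|\frac d{ds}\int F_s\,d\nu\Big|\le C\|F\|_{C^1}\Big(o\Big(\frac1{|\log h|}\Big)
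+\sum_{j\in J}\Big(\frac h\delta e^{\la_js}+\delta e^{-\la_js}\Big)
+\sum_{j\notin J}\sqrt h\,e^{\la_j|s-t_h/2|}\Big).
\end{multline*}
For $j\in J$ we have $he^{\la_jt}\le\delta^2+o(1)$. So the integral of the right-hand side over $(0,t)$ is at most $C\delta\|F\|_{C^1}+o(1)$. Finally,
\[
m(\sigma)a_t=a_t\,m(\delta^2B\zeta),\qquad B=\mathrm{diag}\Big(\frac{he^{\la_jt}}{2\la_j\delta^2}\Big)_{j\in J},
\]
and the entries of $B$ tend to $\lim he^{\la_jt_h}/(2\Lambda)$. We conclude by (ii) and the change of variable $\zeta\mapsto\delta^2\zeta$.
\end{Proof}

\begin{remark}\label{re:mirror}
{\rm The sequence $\psi^*=\overline{R(k_0)\psi}$ is admissible with the same $\la$, hence with the same $J$. Its limit measure is the image of $\mu$ under $x\mapsto xk_0$. Passing to $\psi^*$ exchanges the stable and the unstable directions.}
\end{remark}

\section{Inverse inequalities}

\subsection{Preliminary results}

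We need two uncertainty principles in Euclidean space. The first is a relative of Beurling's gap theorem \cite{Be}, and a qualitative counterpart of the results of \cite{BD,Co}; see \cite{BF} for an elementary proof of the latter. The argument is the one used in the microlocal proof of Holmgren's theorem \cite{Sj}.

\begin{lemma}\label{le:gap}
Let $f\in\mathcal S'(\R^\ell)$ vanish on a nonempty open set. Assume that there is a sequence $\rho_k\to\infty$ with the following property: every line through the origin contains the centre of a ball which is disjoint from $\rho_k^{-1}\supp\hat f$ for all large $k$. Then $f=0$.
\end{lemma}

\begin{Proof}
Suppose that $S=\supp f$ is nonempty. Take a point outside $S$ and a point of $S$ nearest to it. After a translation we may assume that $0\in S$ and that $\dist(se,S)\ge s$ for $0\le s\le s_0$, where $e$ is a unit vector and $s_0>0$.

For $\rho=\rho_k$ consider the entire function $\Phi_\rho(z)=\langle f,e^{-\rho(\cdot-z)^2/2}\rangle$ of $z=x+i\xi\in\C^\ell$. We estimate it directly and by Parseval's formula, inserting cutoffs to small neighbourhoods of the two supports. Since $f$ is tempered, this gives
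\begin{equation}\label{eq:fbi}
\frac2\rho\log|\Phi_\rho(z)|\le|\xi|^2-\max\big\{\dist(x,S),\ \dist(-\xi,\rho^{-1}\supp\hat f)\big\}^2+o(1),
\end{equation}
uniformly for $z$ in bounded sets.

Let $x\in\R^\ell$ with $|x|\le\eps$. The function
\[
p(s,t)=\frac1\rho\log|\Phi_\rho(x+(s+it)e)|+\frac{s^2-t^2}2
\]
is subharmonic. By \eqref{eq:fbi} and our assumption there are $c_0>0$ and a compact interval $I\not\ni0$ of positive length, independent of $x$ and $\eps$, such that on bounded sets, up to $o(1)$,
\[
p\le\frac{s^2}2,\qquad p\le s_0\eps\ \text{ if }0\le s\le s_0,\qquad p\le-c_0\ \text{ on }\{0\}\times I .
\]
Take a rectangle $(0,s_0)\times(-t_0,t_0)$ with $I\subset(-t_0,t_0)$. Let $H\not\equiv0$ be harmonic in it, with continuous boundary values in $[0,c_0]$ supported in $\{0\}\times I$. By the maximum principle $p\le s_0\eps-H+o(1)$ in the rectangle. By Hopf's lemma $H\ge c_1s$ near the origin, with $c_1>0$. The mean value inequality on a small circle of radius $s_1$ now gives
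\[
p(0,0)\le s_0\eps+\frac{s_1^2}2-\frac{c_1s_1}\pi+o(1).
\]
We choose first $s_1$ and then $\eps$ so that this constant is negative. Then $\Phi_\rho(x)$ decays exponentially in $\rho$, uniformly for $|x|\le\eps$. But $(\rho/2\pi)^{\ell/2}\Phi_\rho\to f$ in the sense of distributions on $\R^\ell$. Hence $0\notin S$, a contradiction.
\end{Proof}

The second principle concerns a strip whose thickness does not exceed its curvature. It is essential that the constant is independent of $\kappa$. The bilinear estimate in the proof goes back to Fefferman \cite{Fe} and Zygmund \cite{Zy}.

\begin{lemma}\label{le:curved}
Let $A:\R^2\to[0,1]$ be smooth and $0<\eta\le1$. Assume that
\[
|\partial_{\zeta_1}A|\le N,\qquad \int_s^{s+1}A(\zeta_1,\zeta_2)\,d\zeta_1\le\eta\quad\text{for all }s,\zeta_2\in\R .
\]
Let $Y$ be either a strip $[s_0,s_0+1]\times\R$, or a set
\[
\{(r_1,r_2):\ r_1\in I,\ |r_2-\gamma(r_1)|\le\kappa\},
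\]
where $I$ is a compact interval, $\gamma\in C^2(I)$, $\kappa>0$ and $\kappa\le|\gamma''|\le4\kappa$. Then every $f\in L^2(\R^2)$ supported in $Y$ satisfies
\[
\int A|\hat f|^2d\zeta\le C\sqrt\eta\,\log(2+N/\eta)\,\|f\|^2
\]
with an absolute constant $C$.
\end{lemma}

\begin{Proof}
Let $A=\sum_{k\ge0}A_k$ be a Littlewood--Paley decomposition in the variable $\zeta_1$ only, the $k$-th multiplier being supported in $2^{k-1}\le|r_1|\le2^{k+1}$ for $k\ge1$. Then $|A_0|\le C\eta$. For $k\ge1$ the $L^2$ norm of $A_k(\cdot,\zeta_2)$ on any unit interval is at most
\[
\eta_k=C\min\{\sqrt\eta,\,N2^{-k}\}.
\]
For a straight strip $\int A_k|\hat f|^2=0$ when $k\ge1$, and we are done. For a curved strip it suffices to prove that $|\int A_k|\hat f|^2|\le C\eta_k\|f\|^2$ for $k\ge1$.

Extend $\gamma$ to $\R$ with the same bounds on $\gamma''$. Cut $f$ into pieces according to a partition of the $r_1$-axis into intervals of length $2^{k-3}$. For two pieces $f_1,f_2$ the integral $\int A_k\hat f_1\overline{\hat f_2}$ vanishes unless the distance between their intervals lies in $[2^{k-2},2^{k+1}]$. Each piece has boundedly many such partners. So it is enough to show that, for such a pair,
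\begin{equation}\label{eq:pair}
\Big|\int A_k\hat f_1\overline{\hat f_2}\,d\zeta\Big|\le C\eta_k\|f_1\|\,\|f_2\| .
\end{equation}
A substitution $r_2\mapsto(r_2-qr_1)/\kappa$ dilates $\zeta_2$ and translates $\zeta_1$ by a multiple of $\zeta_2$, so it preserves the bound on $A_k$. We may thus assume that $\kappa=1$ and that $|\gamma'|\le C2^k$ near both intervals.

Fix a Schwartz function $\vartheta_0\ge0$, $\vartheta_0\not\equiv0$, with spectrum in $[-1/8,1/8]$. For $z\in\R^2$ let
\[
\vartheta_z(\zeta)=\vartheta_0(2^{-k}(\zeta_1-z_1))\,\vartheta_0(\zeta_2-z_2).
\]
The inverse transforms of $\vartheta_z\hat f_1$ and $\vartheta_z\hat f_2$ are supported in sets $Y_1,Y_2\subset\{|r_2-\gamma(r_1)|\le C\}$ lying over intervals at distance at least $2^{k-3}$. If $r\in Y_1\cap(Y_2+y)$, then
\[
|y_1|\ge2^{k-3},\qquad|\gamma(r_1)-\gamma(r_1-y_1)-y_2|\le C .
\]
The derivative of $r_1\mapsto\gamma(r_1)-\gamma(r_1-y_1)$ has modulus at least $|y_1|$. Hence $Y_1\cap(Y_2+y)$ has area at most $C2^{-k}$, for every $y$. By Plancherel's theorem and the Cauchy--Schwarz inequality,
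\[
\big\|\vartheta_z\hat f_1\,\overline{\vartheta_z\hat f_2}\big\|\le C2^{-k/2}\|\vartheta_z\hat f_1\|\,\|\vartheta_z\hat f_2\| .
\]
On the other hand $\|\vartheta_zA_k\|\le C2^{k/2}\eta_k$. Since $\int\vartheta_z^2\,dz$ and $\int\vartheta_z^3\,dz$ are positive constant multiples of $2^k$, the left-hand side of \eqref{eq:pair} is at most
\[
C2^{-k}\eta_k\int\|\vartheta_z\hat f_1\|\,\|\vartheta_z\hat f_2\|\,dz\le C\eta_k\|f_1\|\,\|f_2\| .
\]
This completes the proof.
\end{Proof}

\subsection{Estimates near totally geodesic surfaces}

Throughout this subsection $\psi$ is an admissible sequence whose limit measure satisfies
\begin{equation}\label{eq:notfull}
\Sigma:=\supp\mu\ne Q .
\end{equation}
We fix two indices $i\ne j$ in $J$ and a real matrix $w$ of determinant $\pm1$, and write
\[
g_i^{-1}wg_j=\begin{pmatrix}\alpha&b\\c&\beta\end{pmatrix}.
\]
The four entries are functions of $g\in G$, defined up to a common sign, which we fix locally. The equations $b=c=0$ say that in the factors $i,j$ the geodesic through $g$ has both endpoints on the graph of $w$. Matrix multiplication gives
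\begin{gather}
b(gn(r))=b+\alpha r_j-\beta r_i-c\,r_ir_j,\qquad c(gn(r))=c,\label{eq:bn}\\
c(gm(\sigma))=c+\beta\sigma_j-\alpha\sigma_i-b\,\sigma_i\sigma_j,\label{eq:cm}\\
X_ib=X_jb=-b/2,\qquad X_ic=X_jc=c/2 .\label{eq:flow}
\end{gather}
Thus, on a stable horosphere, $\{b=0\}$ is a hyperbola with curvature of order $|c|$.

\begin{proposition}\label{pr:cones}
Assume \eqref{eq:notfull}.
\begin{itemize}
\item[(i)] For every $\xi\in\R\cup\{\infty\}$ the sets $\{g:\,g_i\cdot0=\xi\}$ and $\{g:\,g_i\cdot\infty=\xi\}$ are $\mu$-null.
\item[(ii)] If $\cB\subset G$ is compact and $\alpha\beta\ne0$ on $\cB$, then
\[
\lim_{\theta\to0}\ \limsup_{h\to0}\int_{\cB\cap(\{|b|\le\theta|c|\}\cup\{|c|\le\theta|b|\})}|\psi|^2dg=0 .
\]
\end{itemize}
\end{proposition}

\begin{Proof}
We first construct a cutoff to $\Sigma$. Take $F_0\in C^\infty(Q;[0,1])$ equal to $1$ on $\Sigma$ and to $0$ on a nonempty open set. By Lemma~\ref{le:ratner} and compactness there are $\ell\ge1$ and an integer $q\ge2$ such that, for every $x\in Q$, the function $s\mapsto F_0(xe^{sW_i})$ vanishes on one of the $q$ equal parts of $[0,\ell]$. For an integer $p\ge1$ let
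\[
F(x)=\prod_{k=0}^{p-1}F_0(xa^0_{s_k}),\qquad e^{\Lambda s_k}=\ell q^k .
\]
Since $\Sigma$ is invariant, $F=1$ on $\Sigma$. Along an orbit of $W_i$, the $k$-th factor vanishes on one of the $q$ equal parts of any interval of length $q^{-k}$. Hence
\[
\int_0^1F(xe^{sW_i})\,ds\le(1-1/q)^p\quad(x\in Q),\qquad\|F\|_{C^1}\le Cq^p .
\]

Let $A_x(\zeta)=F(xa_tm(B\zeta))$, with $t$ and $B$ as in Proposition~\ref{pr:fourier}(iv). As a function of $(\zeta_i,\zeta_j)$ it satisfies the assumptions of Lemma~\ref{le:curved} with $\eta=C(1-1/q)^p$ and $N=Cq^p$. Given $\eps>0$, we fix $p$ so large that the constant in that lemma is less than $\eps$. Let $Y\subset\R^J$ be the product of a set as in Lemma~\ref{le:curved}, in the variables $(r_i,r_j)$, with the space of the other variables. After a Fourier transform in the other variables, the lemma gives $\|A_x\widehat{\one_Yv_x}\|^2\le\eps\|\one_Yv_x\|^2$. Splitting $\|\one_Yv_x\|^2=\langle\hat v_x,\widehat{\one_Yv_x}\rangle$ according to $1=(1-A_x)+A_x$, we get
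\[
\|\one_Yv_x\|\le\|(1-A_x)\hat v_x\|+\sqrt\eps\,\|v_x\| .
\]
Now we use Proposition~\ref{pr:fourier}(iv) for $1-F$, which vanishes on $\Sigma$. For a compact $\cB'\subset G$ and any measurable family $Y_g$ of such sets, we obtain
\begin{equation}\label{eq:strips}
\int_{\cB'}\|\one_{Y_g}v_g\|^2dg\le C_{\cB'}\,(\eps+q^p\delta)+o(1).
\end{equation}
We fix $\delta$ so small that $q^p\delta\le\eps$, and we decrease it below if necessary.

(i) Let $E=\{g:\,|g_i^{-1}\xi|<\theta\}$. The point $gn(\delta^2r)$ lies in $E$ if and only if $|g_i^{-1}\xi-\delta^2r_i|<\theta$. If $2\theta\le\delta^2$, this confines $r$ to a straight strip. By Proposition~\ref{pr:fourier}(i) and \eqref{eq:strips}, $\limsup\int_{\cB\cap E}|\psi|^2\le C_\cB\,\eps$ for every compact $\cB$. Since $E$ is an open neighbourhood of $\{g_i\cdot0=\xi\}$ and $\eps$ is arbitrary, this set is null. Remark~\ref{re:mirror} gives the same for the other set.

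(ii) Let $E=\{|b|\le\theta|c|\}$, and let $\cB'$ be a compact neighbourhood of $\cB$ on which $\alpha\beta\ne0$. For Haar almost every $g\in\cB'$ we have $c\ne0$. By \eqref{eq:bn}, the condition $gn(r)\in E$ reads
\[
|r_j-\gamma(r_i)|\le\frac{\theta|c|}{|\alpha-cr_i|},\qquad\text{where}\quad
\gamma(s)=\frac{\beta s-b}{\alpha-cs},\quad|\gamma''(s)|=\frac{2|c|}{|\alpha-cs|^3}.
\]
If $\delta$ is small, then $|cs|\le|\alpha|/5$ for $|s|\le\delta$, so $|\gamma''|$ varies there by a factor less than $4$. The dilation which turns $f_g$ into $v_g$ multiplies $\gamma''$ by $\delta^2$ and the thickness by $\delta^{-2}$. Both quantities are proportional to $|c|$. Hence, if $\theta\delta^{-4}$ is small in terms of $\cB'$, the dilated set lies in a curved strip as in Lemma~\ref{le:curved}, whatever the size of $c$. By Proposition~\ref{pr:fourier}(i) and \eqref{eq:strips}, $\limsup\int_{\cB\cap E}|\psi|^2\le C_\cB\,\eps$.

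The map $g\mapsto gk_0$ exchanges $|b|$ with $|c|$ and $|\alpha|$ with $|\beta|$. So the set $\{|c|\le\theta|b|\}$ is handled by Remark~\ref{re:mirror}.
\end{Proof}

It remains to consider the region where $|b|$ and $|c|$ are comparable. Trajectories cross it in bounded time, which we exploit by positive commutators. At distance $O(\sqrt h)$ from $\{b=c=0\}$ we also need the classical uncertainty principle, which plays a similar role for cat maps in \cite{Ki}.

\begin{proposition}\label{pr:null}
Under assumption \eqref{eq:notfull}, the set $\{g\in G:\,c(g)=0\}$ is $\mu$-null.
\end{proposition}

\begin{Proof}
{\em Step 1: reduction to $b=c=0$.} Let $\Gamma_w=\{\gamma\in\Gamma:\gamma_i^{-1}w\gamma_j=\pm w\}$. The functions $b^2$ and $c^2$ are defined on the covering $\widetilde Q=\Gamma_w\backslash G$ of $Q$. Suppose that $c(g)=c(\gamma g)=0$ with $\gamma\in\Gamma\setminus\Gamma_w$. Then $g_i\cdot\infty$ is fixed by the nontrivial M\"obius map $\gamma_i^{-1}w\gamma_jw^{-1}$, so it belongs to a fixed countable set. By Proposition~\ref{pr:cones}(i), the projection of $\{c=0\}\subset\widetilde Q$ to $Q$ is injective outside a null set. Thus $\{c=0\}$ is an invariant subset of $\widetilde Q$ of finite measure. As $|b(ga_t^0)|=e^{-\Lambda t}|b(g)|$, Poincar\'e's recurrence theorem shows that $b=0$ almost everywhere on it. So we have to prove that
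\[
\cN=\{b=c=0\}\subset\widetilde Q
\]
is null, and we know that $\mu(\cN)\le1$.

Let $\cB$ be a compact neighbourhood of a point of $\cN$, and $\cB'$ a compact neighbourhood of $\cB$. We take them so small that they lift homeomorphically to $G$, project injectively to $Q$, and $|\alpha\beta|\ge1/2$ on $\cB'$. For every $\eps>0$ there is $\chi\in C_c^\infty(\widetilde Q;[0,1])$ with
\begin{equation}\label{eq:chi}
\chi=1\text{ near }\cB'\cap\cN,\qquad\int|\cX^0\chi|\,d\mu\le\eps .
\end{equation}
Indeed, choose $\chi_0\in C_c^\infty(\widetilde Q;[0,1])$ equal to $1$ near $\bigcup_{0\le s\le1}(\cB'\cap\cN)a^0_s$ and such that $\|\chi_0-\one_\cN\|_{L^1(\mu)}\le\eps/2$, and set $\chi(g)=\int_0^1\chi_0(ga_s^0)\,ds$.

The estimates of Section~\ref{se:spectral} extend to compactly supported functions on $\widetilde Q$ by summation over the fibres. The constants then depend on the support.

{\em Step 2: the region $|b|,|c|\le K\sqrt h$.} We claim that for every $K\ge1$
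\begin{equation}\label{eq:core}
\lim_{h\to0}\int_{\cB\cap E}|\psi|^2dg=0,\qquad E=\{|b|\le K\sqrt h,\ |c|\le K\sqrt h\}.
\end{equation}
Let $q_0=c^2/(c^2+h)$. By \eqref{eq:bn} and \eqref{eq:flow}, a constant multiple of $\chi q_0$ satisfies the assumptions of Proposition~\ref{pr:fourier}(iii), and
\[
\cX q_0=(\la_i+\la_j)\frac{hc^2}{(c^2+h)^2}\ge0 .
\]
Using also Proposition~\ref{pr:fourier}(ii) for $|\cX^0\chi|$, we obtain
\begin{equation}\label{eq:q0}
\int\chi\,\cX q_0\,d\nu\le\eps+C_\chi\delta+o(1).
\end{equation}

We now estimate the right-hand side of Proposition~\ref{pr:fourier}(i). By \eqref{eq:bn}, only those $g\in\cB'$ with $|c|\le K\sqrt h$ and $|b|\le C\delta$ contribute when $h$ is small. For such $g$ the variable $r$ ranges in the strip
\[
S_g=\{r:\ |b+\alpha r_j-\beta r_i|\le2K\sqrt h\}.
\]
Let $0<\eta<1$ and $\delta\le\eta^2$. We split the frequencies of $f_g$ into three parts.

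The first part is the strip
\[
S'_g=\{\zeta:\ |c+\beta\sigma_j-\alpha\sigma_i|\le2\eta\sqrt h\}.
\]
It is defined by requiring that $e\cdot\zeta$ lie in an interval of length $4\eta/\sqrt h$, where $e\in\R^J$ has the two nonzero components $e_i=-\alpha/2\la_i$ and $e_j=\beta/2\la_j$. The corresponding Fourier multiplier acts separately on each line $r+\R e$. Since
\[
|\alpha e_j-\beta e_i|=|\alpha\beta|\Big(\frac1{2\la_i}+\frac1{2\la_j}\Big)
\]
is bounded from below, $S_g$ meets each such line in a parameter interval of length at most $CK\sqrt h$. In one variable, the squared norm of the product of a cutoff in space and a cutoff in frequency is at most the product of the two lengths. So this part contributes at most $CK\eta$.

The second part consists of the remaining $\zeta$ with $|\zeta|>1/(\eta\sqrt h)$. By Proposition~\ref{pr:fourier}(ii) it contributes at most $C\eta^2$.

In the third part $|\sigma|\le C\sqrt h/\eta$ and $\zeta\notin S_g'$. For small $h$, formula \eqref{eq:cm} gives
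\[
\eta\sqrt h\le|c(gm(\sigma))|\le(K+C/\eta)\sqrt h .
\]
Hence $\cX q_0$ is bounded from below at $gm(\sigma)$ by a positive constant depending on $K$ and $\eta$. Moreover $\chi(gm(\sigma))=1$ if $\delta$ and $h$ are small. By \eqref{eq:q0} and the definition of $\nu$, this part contributes at most $C_{K,\eta}(\eps+C_\chi\delta)+o(1)$.

Choosing $\eta$, $\eps$ and $\delta$ small, in this order, we get \eqref{eq:core}.

{\em Step 3: conclusion.} Let
\[
q_1=\frac{c^2+K^2h}{b^2+c^2+2K^2h}.
\]
On the support of $\chi$ we have $|\nabla q_1|\le C_\chi/(K\sqrt h)$. Thus \eqref{eq:transport} with $F=\chi q_1$ and $\varphi=\psi$, together with \eqref{eq:adm} and \eqref{eq:chi}, gives
\[
\int\chi\,(\cX q_1)\,|\psi|^2dg\le\eps+\frac{C_\chi}K+o(1).
\]
By \eqref{eq:flow},
\[
\cX q_1\ge\frac{2(\la_i+\la_j)\,b^2c^2}{(b^2+c^2+2K^2h)^2}.
\]
This is at least $(\la_i+\la_j)\theta^2/8$ at the points outside $E$ where $|b|>\theta|c|$ and $|c|>\theta|b|$.

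Let $\cB^\circ$ be the interior of $\cB$. Since $\cB\cap\{\chi=1\}$ is a neighbourhood of $\cB^\circ\cap\cN$, we deduce with the help of \eqref{eq:core} that
\[
\mu(\cB^\circ\cap\cN)\le\frac C{\theta^2}\Big(\eps+\frac{C_\chi}K\Big)
+\limsup_{h\to0}\int_{\cB\cap(\{|b|\le\theta|c|\}\cup\{|c|\le\theta|b|\})}|\psi|^2dg .
\]
We let $K\to\infty$, then $\eps\to0$, and finally $\theta\to0$. By Proposition~\ref{pr:cones}(ii), $\mu(\cB^\circ\cap\cN)=0$.
\end{Proof}

\subsection{The inverse inequality at high frequency}

The proof of the next theorem uses weak limits of translates, in the manner of Beurling \cite{Be}.

\begin{theorem}\label{th:full}
Every limit measure of an admissible sequence has support equal to $Q$.
\end{theorem}

\begin{Proof}
Assume \eqref{eq:notfull}. By Lemma~\ref{le:ratner} and Proposition~\ref{pr:null}, for $\mu$-almost every $y$ all the orbits $y\,n(\R e)$ with $e\in\R^J\setminus\{0\}$ are dense. (If $|J|=1$, the lemma alone suffices.) Almost every $y$ is also recurrent, that is, $ya^0_{s_k}\to y$ for some sequence $s_k\to+\infty$. Let $\cC$ be a compact set of points with both properties, such that $\mu(\cC)>0$.

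{\em Step 1: construction of a distribution.} With $t$ as in Proposition~\ref{pr:fourier}(iv) and $e^{-\Lambda s}=\delta^2$, put $x^+=xa_t$ and $x^-=xa^0_{-s}$. Since $x^-n(r)=x\,n(\delta^2r)a^0_{-s}$, the image of $|v_x(r)|^2dr\,dx$ under $(x,r)\mapsto x^-n(r)$ is a translate of $|\psi^+|^2dx$ by $a^0_{-s}$. It tends to $\mu$ for every fixed $\delta$. We now let $\delta=\delta(h)\to0$ so slowly that this remains true, that $B\to B^0$, and that the image of $|\hat v_x(\zeta)|^2d\zeta\,dx$ under $(x,\zeta)\mapsto x^+m(B\zeta)$ tends to $\mu$ as well.

Take a real $F\in C^\infty(Q)$ with zero set $\Sigma$, and define $v_x'$, $v_x''$ by
\[
v'_x(r)=F(x^-n(r))\,v_x(r),\qquad\widehat{v''_x}(\zeta)=F(x^+m(B\zeta))\,\hat v_x(\zeta).
\]
There are positive numbers $\eta_h\to0$ with $\int_Q(\|v_x'\|^2+\|v''_x\|^2)\,dx\le\eta_h^2$.

For $z=(r,\zeta)\in\R^J\times\R^J$ let $\cV v(z)$ be the Fourier transform of $\phi(\cdot-r)v$ at $\zeta$. The map $\cV$ is an isometry of $L^2$ spaces. Set
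\[
D(v;z)^2=\int|\cV v(z')|^2(1+|z-z'|)^{-2|J|-1}dz',\qquad\text{so that}\quad\int D(v;z)^2dz=C\|v\|^2 .
\]
Since $\cV$ maps Schwartz functions continuously to Schwartz functions, $|\langle v,\varphi\rangle|$ is bounded by $D(v;0)$ times a fixed Schwartz seminorm of $\varphi$.

Let $\cC_h$ be open neighbourhoods of $\cC$ shrinking to $\cC$. Consider the set of all $(x,r,\zeta)$ such that $x^-n(r+r')\in\cC_h$ for some $|r'|\le1$. Its measure with respect to $|\cV v_x(z)|^2dz\,dx$ is at least that of $\{x^-n(r)\in\cC_h\}$ with respect to $|v_x(r)|^2dr\,dx$. So it is at least $\mu(\cC)/2$ if $\cC_h$ shrinks slowly enough. Hence this set contains a point $(x,z)$, $z=(r_0,\zeta_0)$, at which $\cV v_x(z)\ne0$ and
\[
D(v_x;z)^2+\eta_h^{-2}\big(D(v'_x;z)^2+D(v''_x;z)^2\big)\le C|\cV v_x(z)|^2 ,
\]
with $C$ independent of $h$.

The functions $e^{-i\zeta_0\cdot r}v_x(r+r_0)/\cV v_x(z)$ are then bounded in $\mathcal S'(\R^J)$, and their scalar products with $\phi$ have constant nonzero modulus. A subsequence converges to some $f\ne0$. The functions obtained from $v'_x$ and $v''_x$ by the same translation, modulation and division tend to $0$ in $\mathcal S'$. We may assume that $x^-n(r_0)\to y$ and $x^+m(B\zeta_0)\to y'$ in $Q$. The multipliers that define $v_x'$ and $v_x''$ have uniformly bounded derivatives of every order, and after translation they converge locally uniformly. Passing to the limit, we get $F(yn(\cdot))f=0$ and $F(y'm(B^0\cdot))\hat f=0$, whence
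\begin{equation}\label{eq:supports}
\supp f\subset\{r:\ yn(r)\in\Sigma\},\qquad\supp\hat f\subset\{\zeta:\ y'm(B^0\zeta)\in\Sigma\}.
\end{equation}
By construction $yn(r')\in\cC$ for some $r'\in\R^J$. After translating $f$ we may assume that $y\in\cC$.

{\em Step 2: the contradiction.} By Lemma~\ref{le:ratner} and \eqref{eq:supports}, $\hat f$ vanishes on a nonempty open set. Let $ya^0_{s_k}\to y$ with $s_k\to+\infty$, and put $\rho_k=e^{\Lambda s_k}$. Since $\Sigma$ is invariant and $n(\rho_kr)a^0_{s_k}=a^0_{s_k}n(r)$ for $r\in\R^J$,
\[
\rho_k^{-1}\supp f\subset\{r:\ ya^0_{s_k}n(r)\in\Sigma\}.
\]
Every line through the origin of $\R^J$ contains a point $r$ with $yn(r)\notin\Sigma$. A small ball centred at $r$ misses $\rho_k^{-1}\supp f$ for all large $k$. Lemma~\ref{le:gap}, applied to $\hat f$, gives $f=0$, which is a contradiction.
\end{Proof}

\begin{theorem}\label{th:res}
For every nonempty open set $\omega\subset M$ there are $C,\tau_0>0$ such that \eqref{eq:res} holds.
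\end{theorem}

\begin{Proof}
By density it suffices to consider smooth $u$. If the statement failed, there would be sequences $\tau=h^{-2}\to\infty$ and $u$ satisfying the assumptions of Lemma~\ref{le:lift}. That lemma would give a limit measure vanishing on a nonempty open subset of $Q$, contrary to Theorem~\ref{th:full}.
\end{Proof}

We pass from \eqref{eq:res} to the evolution equation by the argument of Burq and Zworski \cite{BZ}.

\begin{proposition}\label{pr:high}
For every $T>0$ there is $k_1\geq1$ such that \eqref{eq:inverse} holds for all series \eqref{eq:series} with $z_k=0$ for $k<k_1$.
\end{proposition}

\begin{Proof}
Fix $\chi\in C_c^\infty(0,T)$ with $\|\chi\|=1$, and put $\eps=1/(2\|\chi'\|^2)$. The function
\[
u(\tau)=(2\pi)^{-1/2}\int e^{it\tau}\chi(t)z(t)\,dt
\]
takes values in $H^2(M)$, and by Plancherel's theorem
\[
\int\|u(\tau)\|^2d\tau=\|z^0\|^2,\qquad\int\|(L-\tau)u(\tau)\|^2d\tau=\|\chi'\|^2\|z^0\|^2 .
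\]
Since $\tau^{-1/2}\log\tau\to0$, the potential can be absorbed in \eqref{eq:res}. So there is $\tau_*$ such that, for $\tau\ge\tau_*$,
\[
\|u(\tau)\|^2\le C\|u(\tau)\|^2_{L^2(\omega)}+\eps\|(L-\tau)u(\tau)\|^2 .
\]
If $\tau_{k_1}\ge\tau_*+\eps^{-1/2}$, the same holds for $\tau<\tau_*$ by the spectral theorem. Integration in $\tau$ gives $\|z^0\|^2\le2C\int_0^T|\chi|^2\|z\|^2_{L^2(\omega)}dt$.
\end{Proof}

\subsection{Haraux type estimates}

The finitely many missing terms are recovered by Haraux's method \cite{Ha}. We use the one-sided form of his operators found in \cite[Section 5.3]{LS}.

\begin{theorem}\label{th:inverse}
For every $T>0$ and every nonempty open set $\omega\subset M$, inequality \eqref{eq:inverse} holds for all $z^0\in L^2(M)$.
\end{theorem}

\begin{Proof}
Let $k_1$ be given by Proposition~\ref{pr:high} for the time $T/2$, and put $\eps=T/(2k_1)$. For $k<k_1$ define
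\[
I_kz(t)=z(t)-\frac1\eps\int_0^\eps e^{i\tau_ks}z(t+s)\,ds .
\]
This operator has norm at most $2$ from $L^2((0,T'+\eps)\times\omega)$ to $L^2((0,T')\times\omega)$, for every $T'>0$. It multiplies the $l$-th term of \eqref{eq:series} by
\[
1-\frac1\eps\int_0^\eps e^{i(\tau_k-\tau_l)s}ds ,
\]
a number which vanishes only for $l=k$ and tends to $1$ as $l\to\infty$. Applying Proposition~\ref{pr:high} to $I_1\cdots I_{k_1-1}z$, we obtain
\begin{equation}\label{eq:tail}
\sum_{k\ge k_1}\|z_k\|^2\le C\int_0^T\|z(t)\|^2_{L^2(\omega)}dt .
\end{equation}
By the triangle inequality the quadratic form
\[
\int_0^T\Big\|\sum_{k<k_1}z_ke^{-i\tau_kt}\Big\|^2_{L^2(\omega)}dt
\]
is bounded by a multiple of the same integral. If this form vanishes, then $z_k=0$ on $\omega$ for $k<k_1$, because the exponentials are linearly independent. Since $|\Delta z_k|\le C|z_k|$ and $M$ is connected, unique continuation \cite{Ar} gives $z_k=0$. So the form is positive definite on a finite-dimensional space, and it controls $\sum_{k<k_1}\|z_k\|^2$. Together with \eqref{eq:tail} this proves the theorem.
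\end{Proof}

\section{A reachability result}

We can now state our main result.

\begin{theorem}\label{th:reach}
Let $d\ge2$, let $\Gamma\subset PSL_2(\R)^d$ be a torsion free, irreducible, cocompact lattice, and let $M=\Gamma\backslash(\Hy^2)^d$. Let $V\in L^\infty(M)$ be real and let $\omega\subset M$ be a nonempty open set.
\begin{itemize}
\item[(i)] For every $T>0$ and $y_1\in L^2(M)$ there is $p\in L^2((0,T)\times\omega)$ such that the solution of \eqref{eq:control} satisfies $y(T)=y_1$. One can take $\|p\|\le C\|y_1\|$ with $C$ independent of $y_1$.
\item[(ii)] There is $c_\omega>0$ such that $\|u\|_{L^2(\omega)}\ge c_\omega\|u\|_{L^2(M)}$ for every eigenfunction $u$ of $-\Delta+V$.
\end{itemize}
\end{theorem}

\begin{Proof}
By Theorem~\ref{th:inverse}, the operator $\Psi$ of Section~\ref{se:HUM} is an isomorphism. Statement (i) follows on taking for $p$ the restriction to $(0,T)\times\omega$ of
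\[
ie^{-itL}\Psi^{-1}e^{iTL}y_1 .
\]
Statement (ii) is \eqref{eq:inverse} for a series with a single term.
\end{Proof}

\begin{remark}
{\rm Since the free evolution is unitary, (i) implies that any initial state can be steered to any final state. Irreducibility enters only through Lemma~\ref{le:ratner}. The theorem does not cover reducible quotients, such as the product of two closed hyperbolic surfaces, or quotients of other symmetric spaces of higher rank.}
\end{remark}

\end{document}
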